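\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{empt}[prop]{}
\newtheorem{defi}[prop]{Definition}
\newtheorem*{nota*}{Notation}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\gr}{\mathrm{gr}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title{An open image theorem for the slope filtration of\\ overconvergent $F$-isocrystals}
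\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The slope filtration of an overconvergent $F$-isocrystal on a smooth variety over a finite field gives a $p$-adic representation of the geometric fundamental group. We prove that its image is open in its Zariski closure. With D'Addezio's description of that closure, this determines the image up to finite index. We also prove the open image theorem for the compactly supported $p$-adic \'etale cohomology of any variety over a function field with algebraically closed constant field of characteristic $p$. The proof combines crystalline companions with $p$-adic transcendence theory.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $X$ be a smooth geometrically connected variety over a finite field $k$ of characteristic $p$. Caro and Tsuzuki \cite{CT} showed that overconvergent $F$-isocrystals belong to a category of coefficients with Grothendieck's operations. The theory of weights \cite{AC}, the Langlands correspondence \cite{Abe} and the existence of companions \cite{AE,Ke1,Ke2} rest on this result. They show that overconvergent $F$-isocrystals behave like lisse $\ell$-adic sheaves.

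An $F$-isocrystal also has a structure with no $\ell$-adic counterpart. Where its Newton polygon is constant it has a slope filtration, and the graded pieces define a $p$-adic representation $\rho$ of $\pi_1(X)$. For an abelian scheme, $\rho$ is the monodromy of the Igusa tower. The problem is to determine the group $\Gamma=\rho(\pi_1(X_{\bar k}))$.

The first answers concern universal families. They are due to Igusa \cite{Ig}, Ribet \cite{Ri}, Faltings and Chai \cite{FC}, Hida \cite{Hi}, and van Hoften and Xiao \cite{HX}, among others, and they use the special structure of Shimura varieties.

The next step was D'Addezio's parabolicity theorem (\cite{DA2}; see also \cite{DA3}). It applies to every overconvergent $F$-isocrystal with constant slopes and gives the \emph{Zariski closure} of $\Gamma$. This closure is a form of the centralizer $Z_G(\nu)$ of the slope cocharacter $\nu$ in the overconvergent monodromy group $G$.

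It remains to pass from the Zariski closure to $\Gamma$ itself. For $\ell\neq p$ this is automatic, because the radical of a geometric monodromy group is unipotent \cite[1.3.8]{De}. But $Z_G(\nu)$ can have a central torus of any dimension, and a $p$-adic Lie group of dimension one can be Zariski dense in such a torus. The difficulty already occurs for two elliptic curves over a function field: one must exclude that the action on the $p$-power torsion of one is an irrational $p$-adic power of the action on that of the other. We prove that $\Gamma$ is always open in its Zariski closure (\ref{main}), so that
$$\dim\Gamma=\dim Z_G(\nu).$$
No semisimplicity or geometric origin is assumed.

The paper is organized as follows. In the first section we prove that the logarithms of suitable characters of a geometric Galois group satisfy no linear relations other than those with rational coefficients (\ref{linind}). The use of transcendence theory for such a purpose comes from work over number fields by Serre \cite[III]{Se}, Waldschmidt \cite{Wa} and Henniart \cite{He}. In characteristic $p$ the rationality of Frobenius values is not enough (\ref{example}). The additional input is that their slopes, at all places above $p$, range over a finite set.

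In the second section we obtain this finiteness from crystalline companions, and we treat the unipotent radical by weights. We deduce the main theorem, its analogue for the $p$-adic \'etale cohomology of arbitrary varieties (\ref{etale}), and a version of the theorems of Igusa, Ribet and Faltings--Chai for every family of abelian varieties with full $\ell$-adic monodromy (\ref{abelian}).

These results are narrower than the theorem of Caro and Tsuzuki on which they rest. They concern monodromy only, and they give no bound for the index of $\Gamma$. They leave open the larger problem of comparing individual rigid and $\ell$-adic cohomology groups.

\begin{nota*}
We fix $\Qb\subset\Qb_p\subset\Cp$. We write $\log$ for the $p$-adic logarithm with $\log p=0$. Its kernel on the units of $\Qb_p$ consists of the roots of unity. A \emph{Weil number} is an algebraic number which is a unit at all finite places prime to $p$ and whose complex conjugates all have the same absolute value. Weil numbers form a group. By Kronecker's theorem, a Weil number which is also a unit above $p$ is a root of unity.

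Representations of profinite groups are continuous and defined over a finite extension of $\Q_p$. The geometric Frobenius at a closed point $y$ is $\Fr_y$. For an algebraic group $H$, we denote by $H^\circ$ its neutral component and by $R_u(H)$ its unipotent radical.
\end{nota*}

\section{Logarithms of characters of Weil type}

In this section $L/\kappa$ is a regular extension of finitely generated fields of characteristic $p$. We put
$$\Pi=\Gal(L^{\rm sep}/L),\qquad \Delta=\Gal(L^{\rm sep}/L\kappa^{\rm sep}).$$
A \emph{model} of $L/\kappa$ is a smooth morphism $X\to S$ with geometrically connected fibres, where $X$ and $S$ are smooth connected $\F_p$-varieties with function fields $L$ and $\kappa$. A character of $\Pi$ is \emph{constant} if it is trivial on $\Gal(L^{\rm sep}/L\overline{\F}_p)$. Constant characters are trivial on $\Delta$.

\subsection{Proof of the linear independence theorem}

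\begin{defi}\label{weiltype}
A representation $\rho$ of $\Pi$ is \emph{of Weil type} if it factors through $\pi_1(X)$ for some model, and there is a finite set $\Sigma\subset\Q$ with the following property. For every closed point $y$ of $X$ and every eigenvalue $\alpha$ of $\rho(\Fr_y)$:
\begin{itemize}
\item[(a)] $\alpha$ is a Weil number;
\item[(b)] $v(\alpha)/v(\#k(y))\in\Sigma$ for every valuation $v$ of $\Qb$ above $p$.
\end{itemize}
These conditions are stable under subquotients, direct sums, duals, tensor products, and pull-back by morphisms of varieties.
\end{defi}

\begin{theo}\label{linind}
Let $\chi_1,\dots,\chi_m$ be characters of $\Pi$ of Weil type. Then the subspace
$$R=\Big\{c\in\Cp^m\ :\ \sum_i c_i\log\chi_i=0\ \text{ on }\Delta\Big\}$$
is defined over $\Q$.
\end{theo}

We shall use the following theorem of Waldschmidt and Masser \cite{Wa}. An exposition which includes the $p$-adic case is given in \cite{Das}.

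\begin{theo}[Waldschmidt--Masser]\label{WM}
Let $(\alpha_{ij})$ be an $m\times N$ matrix of algebraic numbers which are units in $\Qb_p$. If the $mN$ numbers $\log\alpha_{ij}$ are linearly independent over $\Q$, then the matrix $(\log\alpha_{ij})$ has rank at least $mN/(m+N)$.
\end{theo}

We also need a form of Amitsur's lemma on locally dependent operators \cite{Am}.

\begin{lemm}\label{amitsur}
Let $f_1,\dots,f_m:B\to\Lambda$ be linear maps of $\Q$-vector spaces. Suppose that every nontrivial linear combination of the $f_i$ has infinite rank. Then for every $N$ there are $b_1,\dots,b_N\in B$ such that the $mN$ vectors $f_i(b_j)$ are linearly independent.
\end{lemm}

\begin{proof}
The hypothesis is preserved when $\Lambda$ is divided by a finite-dimensional subspace. By induction we may therefore take $N=1$.

Choose $b$ such that the span $U$ of the $f_i(b)$ has the largest possible dimension $r$. We may assume that $f_1(b),\dots,f_r(b)$ is a basis of $U$. Suppose that $r<m$. Then some nontrivial combination $f$ of the $f_i$ kills $b$. Since $f$ has infinite rank, there is $b'$ with $f(b')\notin U$. The vectors
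$$f_1(b+tb'),\ \dots,\ f_r(b+tb'),\ f(b')$$
are independent for $t=0$, hence for some rational $t\neq0$. As $f(b+tb')=tf(b')$, this contradicts the choice of $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linind}]
There are four steps.

\medskip\noindent
$1^\circ$ {\it Reduction to the case where $\kappa$ is finite.}

Choose a model $X\to S$ on which all the $\chi_i$ satisfy \ref{weiltype}. We claim that a finite \'etale cover of $X$ splits over the geometric generic fibre if and only if it splits over every closed geometric fibre.

Suppose that it splits over the geometric generic fibre. Then it splits over $X\times_S\mathrm{Spec}\,\kappa'$ for some finite extension $\kappa'/\kappa$. Let $S'$ be the normalization of $S$ in $\kappa'$. The scheme $X\times_SS'$ is normal, so the cover splits over it. Since $S'\to S$ is surjective, the cover splits over every geometric fibre. The converse holds because the number of connected components of the geometric fibres of the cover is constant over a dense open subset of $S$.

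For a closed point $s\in S$, let $R_s$ be the space of relations among the $\log\chi_i$ on $\pi_1(X_{\bar s})$. The image of $\sum c_i\log\chi_i$ is a finitely generated $\Z_p$-module. Applying the claim to its finite quotients gives $R=\bigcap_sR_s$. An intersection of subspaces defined over $\Q$ is defined over $\Q$, so it suffices to treat each $X_s$.

From now on $X$ is smooth and geometrically connected over a finite field $k$. We pass to a maximal subfamily whose logarithms are $\Q$-linearly independent on $\Delta$. We must then show that $R=0$. Let $\deg:\pi_1(X)\to\Z_p$ be the homomorphism which is trivial on $\pi_1(X_{\bar k})$ and sends $\Fr_y$ to $\deg y=[k(y):k]$.

\medskip\noindent
$2^\circ$ {\it Let $\xi=\prod\chi_i^{n_i}$ with $n\in\Z^m$ nonzero. Then the $\xi(\Fr_y)$ span an infinite-dimensional subspace of $\Qb^\times\otimes\Q$.}

Suppose not. Then this subspace is contained in $W_E\otimes\Q$, where $W_E$ is the group of Weil numbers of some number field $E$. The valuations of $E$ above $p$ define an injective map
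$$W_E\otimes\Q\longrightarrow\bigoplus_{v\mid p}\Q .$$
By \ref{weiltype}(b), the elements $\xi(\Fr_y)\otimes(\deg y)^{-1}$ have only finitely many images under this map. So they form a finite set. Let $\beta_1,\dots,\beta_r$ be their logarithms. The continuous function
$$\prod_{j=1}^r(\log\xi-\beta_j\deg)$$
on $\pi_1(X)$ vanishes at every Frobenius element. By Chebotarev's theorem it vanishes identically. Its restriction to $\Delta$ is $(\log\xi)^r$. Hence $\log\xi=0$ on $\Delta$, which contradicts the independence arranged in $1^\circ$.

\medskip\noindent
$3^\circ$ {\it Choice of zero-cycles.}

Extend $y\mapsto\chi_i(\Fr_y)$ to a homomorphism, still denoted $\chi_i$, from the group of zero-cycles of $X$ to $\Qb^\times$. Let $Z$ be the subgroup of cycles of degree zero. It has corank one. By $2^\circ$, the maps
$$\chi_i\otimes\Q:Z\otimes\Q\longrightarrow\Qb^\times\otimes\Q$$
therefore satisfy the hypothesis of \ref{amitsur}.

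Fix $N>m(m-1)$. After clearing denominators, we obtain $z_1,\dots,z_N\in Z$ such that the $mN$ algebraic numbers $\chi_i(z_j)$ are multiplicatively independent. They are units in $\Qb_p$, because $\pi_1(X)$ is compact. Hence their logarithms are linearly independent over $\Q$.

\medskip\noindent
$4^\circ$ {\it Conclusion.}

We have $mN/(m+N)>m-1$. By \ref{WM}, the matrix $(\log\chi_i(z_j))$ has rank $m$. Let $c\in R$. The homomorphism $\sum c_i\log\chi_i$ factors through $\Gal(\bar k/k)$, so it is a scalar multiple of $\deg$. It therefore vanishes on every $z_j$, and $c=0$.
\end{proof}

\begin{coro}
Suppose that $\kappa$ is finite and that no nontrivial monomial in the $\chi_i$ has finite order on $\Delta$. For every nonzero $P\in\Cp[T_1,\dots,T_m]$, the closed points $y$ such that
$$P\big(\log\chi_1(\Fr_y),\dots,\log\chi_m(\Fr_y)\big)=0$$
have Dirichlet density zero.
\end{coro}

\begin{proof}
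The image of $\pi_1(X)$ under $(\log\chi_i)_i$ is a free $\Z_p$-module of finite rank. It spans $\Cp^m$ by \ref{linind}, so $P$ induces a nonzero polynomial function on it. The zero set of this function is closed and has Haar measure zero. We conclude by Chebotarev's theorem.
\end{proof}

\begin{exam}\label{example}
Theorem \ref{linind} is false for characters which merely have rational Frobenius values. Let $X=\mathbb{A}^1_{\F_p}$. By Artin--Schreier--Witt theory, each $f\in\Z_p\langle t\rangle$ defines a homomorphism $\psi:\pi_1(X)\to\Z_p$ with $\psi(\Fr_y)=\mathrm{Tr}\,f(\hat y)$, where $\hat y$ is a Teichm\"uller lift of $y$.

Enumerate the closed points as $y_0=0$, $y_1=1$, $y_2,\dots$, and let $P_n\in\Z_p[t]$ be the minimal polynomial of $\hat y_n$. Take
$$f=t+\sum_{n\geq2}p^ng_nP_0\cdots P_{n-1},\qquad g_n\in\Z_p[t].$$
The value of $P_0\cdots P_{n-1}$ at $\hat y_n$ is a unit, and the trace from $\Z_p[\hat y_n]$ to $\Z_p$ is surjective. So the $g_n$ can be chosen successively with $\psi(\Fr_{y_n})\in\Z$. Since $\psi(\Fr_0)=0$ and $\psi(\Fr_1)=1$, we have $\psi(\Delta)=\Z_p$.

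Let $u,w$ be multiplicatively independent integers congruent to $1$ modulo $p^2$. The characters $u^\psi$ and $w^\psi$ have rational Frobenius values. Their logarithms are proportional, with irrational ratio.
\end{exam}

\subsection{A criterion for the algebraicity of a Lie algebra}

Let $\rho$ be an $n$-dimensional representation of $\Pi$. Let $H\subset\GL_{n,\Cp}$ be the Zariski closure of $\rho(\Delta)$. Let $\mathfrak g\subset\mathfrak{gl}_n(\Cp)$ be the $\Cp$-span of the Lie algebra of the $p$-adic Lie group $\rho(\Delta)$. Both $H$ and $\mathfrak g$ are normalized by $\rho(\Pi)$.

\begin{theo}\label{criterion}
Suppose that
\begin{itemize}
\item[\rm(i)] every irreducible constituent of $\rho\otimes\Qb_p$ becomes of Weil type after a constant twist;
\item[\rm(ii)] for some $g\in\rho(\Pi)$, no eigenvalue of $\Ad g$ on $\Lie R_u(H)$ is a root of unity.
\end{itemize}
Then $\mathfrak g=\Lie H$.
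\end{theo}

\begin{proof}
\noindent $1^\circ$ {\it Reduction to the maximal torus quotient.}

An algebraic subgroup whose Lie algebra contains $\mathfrak g$ contains an open subgroup of $\rho(\Delta)$, hence contains $H^\circ$. Thus $\mathfrak h=\Lie H$ is the algebraic hull of $\mathfrak g$. By Chevalley's theorem \cite[7.9]{Bo}, we have $[\mathfrak h,\mathfrak h]=[\mathfrak g,\mathfrak g]\subset\mathfrak g$. Write
$$H^\circ/[H^\circ,H^\circ]=T\times A,$$
with $T$ a torus and $A$ a vector group. It suffices to show that $\mathfrak g$ maps onto $\Lie T\oplus\Lie A$.

By the rigidity of tori, the Zariski closure of $g^{\Z}$ acts on $T$ through a finite group. The group $A$ is a quotient of $R_u(H)$. By (ii), $\Ad g$ therefore has no common eigenvalue on $\Lie T$ and $\Lie A$. The image of $\mathfrak g$ is stable under $\Ad g$, so it is the direct sum of its two projections.

Every subspace of $\Lie A$ is algebraic, so the projection to $\Lie A$ is surjective. It remains to show that no nonzero element of $X^*(H^\circ)\otimes\Cp=(\Lie T)^\vee$ vanishes on $\mathfrak g$.

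\medskip\noindent
$2^\circ$ {\it Reduction to a representation of Weil type with connected monodromy.}

Replace $\rho$ by the direct sum of its constituents, twisted as in (i). This divides $H$ by a unipotent normal subgroup and does not change $X^*(H^\circ)$. So we may assume that $\rho$ is of Weil type.

Next replace $L$ by a finite separable extension, and $\kappa$ by its algebraic closure in that extension. This changes neither $H^\circ$ nor $\mathfrak g$. We can thus arrange that all eigenvalues of all elements of $\rho(\Pi)$ are congruent to $1$ modulo $p^2$. The eigenvalues of such an element generate a torsion-free group, so the Zariski closure of its powers is connected. Consequently $H$ is connected, and so is the Zariski closure $\widehat H$ of $\rho(\Pi)$.

\medskip\noindent
$3^\circ$ {\it The characters of $\widehat H$.}

The image $N$ of $H$ in the connected reductive group $\widehat H/R_u(\widehat H)$ is connected and normal. Its connected centre is a normal torus, hence central. This torus therefore maps with finite kernel to the maximal torus quotient of $\widehat H$. It follows that
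$$X^*(\widehat H)\otimes\Q\longrightarrow X^*(N)\otimes\Q=X^*(H)\otimes\Q$$
is surjective. Choose $\theta_1,\dots,\theta_m\in X^*(\widehat H)$ whose restrictions form a basis of $X^*(H)\otimes\Q$, and put $\chi_i=\theta_i\circ\rho$.

Fix a maximal torus of $\widehat H$. Its character group is generated by the weights of the faithful representation $\widehat H\subset\GL_n$, and every semisimple element of $\widehat H$ is conjugate into it. So there are integers $e_{ij}$, independent of $h\in\widehat H$, such that
$$\theta_i(h)=\prod_j\alpha_j^{e_{ij}}$$
for a suitable ordering $\alpha_1,\dots,\alpha_n$ of the eigenvalues of $h$. Hence the $\chi_i$ are of Weil type.

Since $\rho(\Delta)$ is Zariski dense in $H$, no nontrivial monomial in the $\chi_i$ has finite order on $\Delta$. By \ref{linind}, the $\log\chi_i$ are $\Cp$-linearly independent on $\Delta$. Now suppose that $\sum c_i\,d\theta_i$ vanishes on $\mathfrak g$. Then $\sum c_i\log\chi_i$ vanishes on an open subgroup of $\Delta$, hence on $\Delta$. Thus $c=0$.
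\end{proof}

\section{Application to overconvergent $F$-isocrystals and to $p$-adic \'etale cohomology}

\subsection{Companions, weights and parabolicity}

\begin{empt}\label{setup}
Let $X$ be a smooth geometrically connected variety over $k=\F_q$, with $q=p^a$. Put $K=W(k)[1/p]$ and $\breve K=W(\bar k)[1/p]\subset\Cp$. Let $\E$ be an overconvergent $F$-isocrystal on $X$, for the absolute Frobenius, with constant Newton polygon. After enlarging $k$, we assume that $X$ has a rational point $x$ and that $a\lambda\in\Z$ for every slope $\lambda$.

The operator $\Phi=F^a$ on the fibre $\E_x$ is $K$-linear. Let $\nu$ be the cocharacter of $\GL(\E_x)$ which has weight $a\lambda$ on the part of slope $\lambda$. Let $G\subset\GL(\E_x)$ be the Tannakian monodromy group of the overconvergent isocrystal underlying $\E$. It is normalized by $\Phi$. A multiplicative relation among the eigenvalues of $\Phi$ gives the same additive relation among their valuations. So $\nu$ takes values in the Zariski closure of $\Phi^{\Z}$, and it normalizes $G$. We write $Z_G(\nu)$ for its centralizer in $G$.

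As a convergent $F$-isocrystal, $\E$ has a slope filtration \cite{Ka}. Let $\NN=\bigoplus_\lambda\gr_\lambda\E$, with the $q$-Frobenius structure $p^{-a\lambda}F^a$ on $\gr_\lambda\E$. This object is unit-root. By Crew's equivalence \cite{Cr1}, it corresponds to a $K$-linear representation $\rho$ of $\pi_1(X,\bar x)$. The space of $\rho$ is a $K$-form of $V=\E_x\otimes_K\breve K=\bigoplus V_\lambda$, and $\rho(\Fr_x)$ acts on $V_\lambda$ by $p^{-a\lambda}\Phi$.

The representation $\rho$ commutes with $F$. It therefore takes values in $J(\Q_p)$, where $J$ is the algebraic group over $\Q_p$ of automorphisms of $(V,F)$. Recall that $J\otimes\breve K=\prod\GL(V_\lambda)$. We put
$$\Gamma=\rho(\pi_1(X_{\bar k},\bar x)),$$
and we denote by $M$ the Zariski closure of $\Gamma$ in $J$.
\end{empt}

We use three known results. The first two concern overconvergent isocrystals on $X$ with coefficients in $\Qb_p$ and a linear $q$-Frobenius structure. We call these simply \emph{objects}.

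\begin{theo}[Abe, Abe--Esnault, Kedlaya \cite{Abe,AE,Ke1,Ke2}]\label{companions}
Every irreducible object has a constant twist whose determinant has finite order. The Frobenius eigenvalues of this twist are Weil numbers, and its Frobenius polynomials have coefficients in a single number field $E$. For every embedding $\tau:E\to\Qb_p$, the $\tau$-conjugate polynomials are the Frobenius polynomials of an object.
\end{theo}

\begin{theo}[Abe--Caro \cite{AC}, with \ref{companions}]\label{weights}
Fix an isomorphism $\iota:\Qb_p\simeq\mathbb C$. Every object has a finite increasing filtration whose graded pieces are $\iota$-pure of strictly increasing weights. The isocrystal underlying an $\iota$-pure object is semisimple.
\end{theo}

\begin{theo}[D'Addezio {\cite[Theorem 1.1.1]{DA2}}]\label{parabolic}
The monodromy group of the convergent isocrystal underlying $\E$ is the stabilizer in $G$ of the slope filtration of $\E_x$.
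\end{theo}

The following consequence of \ref{parabolic} is also known (compare \cite{Cr2,DA2,HX}). We recall the argument.

\begin{lemm}\label{closure}
We have $M\otimes\breve K=Z_G(\nu)\otimes\breve K$. Moreover $R_u(Z_G(\nu))\subset R_u(G)$.
\end{lemm}

\begin{proof}
Let $G(\NN)$ be the monodromy group of the convergent isocrystal $\NN$. By \ref{parabolic}, it consists of the graded parts of the elements of $G$ which preserve the slope filtration. Such a graded part is a limit of conjugates under $\nu$, so it lies in $G$. Hence $G(\NN)=Z_G(\nu)$.

This group is normal in the monodromy group of $\NN$ with its Frobenius structure. The quotient is the Tannakian group of the tensor subquotients which come from $\mathrm{Spec}\,k$ (see \cite[Appendix A]{DA1}). Under Crew's equivalence, these correspond to the representations which are trivial on $\pi_1(X_{\bar k})$. This gives the first assertion.

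The group $Z_G(\nu)^\circ$ maps onto the connected centralizer of $\nu$ in $G^\circ/R_u(G)$, which is reductive. This gives the second.
\end{proof}

\subsection{The open image theorem}

\begin{lemm}\label{conditions}
The representation $\rho$ satisfies {\rm(i)} and {\rm(ii)} of \ref{criterion} for $L=k(X)$ and $\kappa=k$.
\end{lemm}

\begin{proof}
(i) The formation of $\rho$ is exact and commutes with extension of coefficients. So $\rho\otimes\Qb_p$ has a filtration whose graded pieces $\rho_j$ are attached to the irreducible constituents $\E_j$ of $(\E,F^a)\otimes_K\Qb_p$.

Choose $c_j\in\Qb_p^\times$ such that the twist $\E_j'$ of $\E_j$ by $c_j$ has determinant of finite order. Write $c_j=p^{r_j}u_j$, where $u_j$ is a unit and $p^{r_j}\in\Qb$ is a rational power of $p$. The eigenvalues of $\Fr_y$ on $\rho_j\otimes u_j^{\deg}$ have the form
$$\alpha\cdot p^{-(r_j+a\lambda)\deg y},$$
where $\alpha$ is a Frobenius eigenvalue of $\E_j'$ at $y$ and $\lambda$ is a slope of $\E$. By \ref{companions}, they are Weil numbers.

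Let $v$ be a valuation of $\Qb$ above $p$. It is induced by an embedding $\Qb\to\Qb_p$. Thus $v(\alpha)/v(\#k(y))$ is a slope at $y$ of one of the finitely many conjugates of $\E_j'$ given by \ref{companions}. Each conjugate has only finitely many Newton polygons, by the Grothendieck--Katz theorem \cite{Ka}. This proves \ref{weiltype}(b).

(ii) Take $g=\rho(\Fr_x)$. By \ref{closure}, $\Lie R_u(H)$ is contained in $\Lie R_u(G)\otimes\Cp$ and commutes with $\nu$. Since it commutes with $\nu$, the operator $\Ad g$ acts on it as $\Ad\Phi$.

By \ref{weights}, $R_u(G)$ acts trivially on the graded pieces of the weight filtration. So each eigenvalue of $\Ad\Phi$ on $\Lie R_u(G)$ is a ratio of two eigenvalues of $\Phi$ of different $\iota$-weights. Such a ratio is not a root of unity.
\end{proof}

\begin{theo}\label{main}
Let $\E$ be an overconvergent $F$-isocrystal with constant Newton polygon on a smooth geometrically connected variety over a finite field. With the notation of \ref{setup}, the group $\Gamma$ is open in $M(\Q_p)$, and $M$ is a $\Q_p$-form of $Z_G(\nu)$. In particular $\dim\Gamma=\dim Z_G(\nu)$.
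\end{theo}

\begin{proof}
The Lie algebra of $\Gamma$ is a $\Q_p$-subspace of $\Lie J$, and
$$\Lie J\otimes_{\Q_p}\Cp=\bigoplus_\lambda\mathrm{End}(V_\lambda\otimes_{\breve K}\Cp).$$
Its $\Cp$-span $\mathfrak g$ therefore has dimension $\dim\Gamma$. By \ref{conditions} and \ref{criterion}, we have $\mathfrak g=\Lie M\otimes\Cp$. So $\Gamma$ is a closed subgroup of $M(\Q_p)$ of full dimension, and it is open. The description of $M$ is \ref{closure}.
\end{proof}

\begin{coro}\label{disjoint}
Let $\E_1,\E_2$ be as in \ref{setup}, with groups $G_1,G_2$ and $\Gamma_1,\Gamma_2$. Suppose that the monodromy group of the overconvergent isocrystal $\E_1\oplus\E_2$ has neutral component $G_1^\circ\times G_2^\circ$. Then the two Galois extensions of $\bar k(X)$ with groups $\Gamma_1$ and $\Gamma_2$ meet in a finite extension.
\end{coro}

\begin{proof}
By \ref{main}, the image of $\pi_1(X_{\bar k})$ in $\Gamma_1\times\Gamma_2$ has dimension $\dim\Gamma_1+\dim\Gamma_2$. It is therefore open.
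\end{proof}

\begin{rema}
Both the overconvergence and the finite ground field are needed. Let $\psi$ be a homomorphism from $\pi_1(X)$ to $\Z_p$ which is surjective on the geometric fundamental group, and let $c\in\Z_p\setminus\Q$. The representation $(1+p^2)^{\psi}\oplus(1+p^2)^{c\psi}$ has an image of dimension $1$ and a Zariski closure of dimension $2$. Taking $X=\mathbb A^1_k$ gives a convergent counterexample over $k$. Taking for $X$ an ordinary elliptic curve over $\bar k$ gives an overconvergent counterexample over $\bar k$.
\end{rema}

\subsection{The $p$-adic \'etale cohomology of arbitrary varieties}

For coefficients which come from geometry, the ground field need not be finite.

\begin{theo}\label{etale}
Let $\Omega$ be an algebraically closed field of characteristic $p$, and let $L'$ be a finitely generated extension of $\Omega$. Let $Y$ be a separated scheme of finite type over $L'$. Then the image of the absolute Galois group of $L'$ in
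$$\GL\big(H^i_{\text{\rm \'et},c}(Y_{\overline{L'}},\Q_p)\big)$$
is open in the group of $\Q_p$-points of its Zariski closure.
\end{theo}

\begin{proof}
We may replace $L'$ by a finite extension. Compactify $Y$, and apply de Jong's alterations \cite{dJ} and proper cohomological descent to the compactification and its boundary. This gives a Galois-stable increasing filtration $W$ of $H^i_{\text{\'et},c}$ such that each $\gr^W_s$ is a subquotient of $H^s_{\text{\'et}}(P_{s,\overline{L'}},\Q_p)$, with $P_s$ smooth and projective.

All these data descend to a regular extension $L/\kappa$ of finitely generated fields, with $\kappa\subset\Omega$ and $L'=\mathrm{Frac}(L\otimes_\kappa\Omega)$. The absolute Galois group of $L'$ maps onto $\Delta$. It therefore suffices to check the hypotheses of \ref{criterion}.

Choose a model $X\to S$ over which each $P_s$ extends to a smooth projective family. Its relative crystalline cohomology in degree $s$ comes from an overconvergent $F$-isocrystal $\E_s$ \cite{La}, which is pure of weight $s$ \cite{KM}. After shrinking $X$ and enlarging its constant field, $\E_s$ is as in \ref{setup}. The slope zero part of the associated representation is $H^s_{\text{\'et}}(P_{s,\overline{L'}},\Q_p)\otimes K$ \cite[II.5]{Il}. Condition (i) now follows from \ref{conditions}.

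By \ref{weights} and \ref{closure}, this representation is semisimple on the geometric fundamental group of $X$ over its constant field. It is then semisimple on $\Delta$, whose image there is a normal subgroup. Hence $R_u(H)$ acts trivially on $\gr^W$.

Let $g$ be the image of an element of $\Pi$ which lifts $\Fr_y$ for a closed point $y$ of $X$. Its eigenvalues on $\gr_s^W$ have complex absolute value $(\#k(y))^{s/2}$. So the eigenvalues of $\Ad g$ on $\Lie R_u(H)$ have absolute value less than $1$. This proves (ii).
\end{proof}

\subsection{The case of abelian varieties}

Let $A\to X$ be a polarized abelian scheme with constant Newton polygon. Let $E$ be a product of totally real number fields, acting on $A$ up to isogeny by Rosati-symmetric endomorphisms. We apply \ref{setup} to the overconvergent $F$-isocrystal $\E$ given by the first cohomology of $A$. We write $\Sp_E$ for the group of $E$-linear automorphisms preserving the polarization form, and $V_p$ for the rational \'etale $p$-adic Tate module.

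\begin{coro}\label{abelian}
Suppose that, for some $\ell\neq p$, the geometric monodromy is Zariski dense in $\Sp_E(V_\ell A_{\bar x})$. Then $\Gamma$ is open in the group of $E$-linear automorphisms of $(V,F)$ which preserve the polarization form. In particular, $\pi_1(X_{\bar k})$ has open image in $\mathrm{Aut}_{E\otimes\Q_p}(V_pA_{\bar x})$.
\end{coro}

\begin{proof}
The group $G$ is contained in the connected group $\Sp_E(\E_x)$. The neutral component of the geometric monodromy group of a pure compatible system is the same at $\ell$ and at $p$ \cite{DA1}. So the two groups have the same dimension, and they are equal. Theorem \ref{main} gives the first assertion.

The parts of slopes $0$ and $1$ are isotropic and dual to each other. Hence $Z_G(\nu)$ maps onto the group of $E$-linear automorphisms of the part of slope $0$. This gives the second assertion.
\end{proof}

\begin{coro}
Let $A_1,\dots,A_m$ be elliptic curves over $k(X)$ with nonconstant $j$-invariants. Suppose that no two of them are isogenous over an algebraic closure of $k(X)$. Then the absolute Galois group of $\bar k(X)$ acts on their \'etale $p$-adic Tate modules through an open subgroup of $(\Z_p^\times)^m$.
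\end{coro}

\begin{proof}
We may shrink $X$ so that the curves extend to ordinary elliptic curves over $X$. Each has geometric $\ell$-adic monodromy group $\mathrm{SL}_2$.

Suppose that the joint monodromy group is smaller than $\mathrm{SL}_2^m$. By Goursat's lemma, two of the $\ell$-adic Tate modules become geometrically isomorphic after a finite extension. They then differ by a constant character, whose square is trivial because their determinants agree. Tate's isogeny theorem over finitely generated fields \cite{Za} shows that the two curves are geometrically isogenous, a contradiction.

So \ref{abelian} applies to $\prod A_i$ with $E=\Q^m$.
\end{proof}

In particular, the tower of $p$-power division fields of a non-isotrivial elliptic curve determines its geometric isogeny class.

\end{document}
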